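\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\mathbb{E}}
\newcommand{\F}{{\cal F}}
\newcommand{\Par}{{\cal P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{The error terms in Guerra's interpolation and the finite-size correction in the Sherrington-Kirkpatrick model.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At every positive temperature, the free energy of the Sherrington-Kirkpatrick model without external field is within $O(N^{-3/4}\log^8N)$ of the Parisi formula. This improves the bound $O(N^{-2/3})$ of Aronow and Lopatto and disproves the prediction that $N^{-2/3}$ is the order of the correction in the spin glass phase. The gain comes from a cavity computation on Derrida-Ruelle cascades.
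\end{abstract}

\section{Introduction.}

Guerra's interpolation \cite{Guerra} expresses the difference between the Parisi formula \cite{Parisi} and the free energy of the Sherrington-Kirkpatrick model \cite{SK} as an integral of nonnegative error terms. Talagrand \cite{T-P} showed that this difference tends to zero. Panchenko and Talagrand \cite{PT} then described the error terms by means of Derrida-Ruelle cascades \cite{Ruelle}: they compare the overlap of two configurations with the point at which the corresponding branches of the cascade separate. These results give no rate. In the spin glass phase the rate was predicted to be $N^{-2/3}$, on the basis of simulations \cite{Billoire} and of a truncation of the Parisi scheme \cite{ABMM}, and recently Aronow and Lopatto \cite{AL} proved an upper bound of exactly this order. In this paper we show that the error is smaller by a power of $N$, so the prediction is false.

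Given $\beta>0$ and i.i.d.\ standard Gaussian $g=(g_{ij})$, consider
$$
H_N(\sigma)=\frac{\beta}{\sqrt{2N}}\sum_{i,j\le N}g_{ij}\sigma_i\sigma_j,\qquad
Z_N=\sum_{\sigma\in\{-1,+1\}^N}e^{H_N(\sigma)},\qquad F_N=\frac1N\e\log Z_N .
$$
For a distribution function $\zeta$ on $[0,1]$, let $\Phi$ solve
\begin{equation}
\partial_s\Phi+\frac{\beta^2}{2}\bigl(\Phi_{xx}+\zeta(s)\Phi_x^2\bigr)=0,\qquad \Phi(1,x)=\log 2\cosh x,
\label{pde1}
\end{equation}
and let $\Par(\zeta)=\Phi(0,0)-\frac{\beta^2}{2}\int_0^1s\zeta(s)ds$. Denote by $\zeta_*$ the minimizer of $\Par$ and let $P=\Par(\zeta_*)$. Throughout, $C$ denotes constants that depend only on $\beta$.

\begin{theorem}\label{Th1}
For every $\beta>0$ and $N\ge2$,
$$
0\le P-F_N\le C N^{-3/4}\log^8N .
$$
\end{theorem}
Equivalently, this bounds the integral of the error terms in \cite{Guerra}, \cite{PT} at the Parisi measure. Replacing Gaussian couplings one at a time by random signs changes $F_N$ by $O(1/N)$, by a fourth order Taylor expansion. Hence the bound on $|P-F_N|$ also holds for the model simulated in \cite{ABMM}.

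We do not determine the exact exponent, and we do not treat zero temperature or an external field. For $\beta>1$, the lower bound $N^{-11/12}/C$ is proved in \cite{AL}. A nonrigorous computation restricted to longitudinal fluctuations \cite{PST} gives an exponent close to $0.8$, which is consistent with Theorem \ref{Th1}.

{\it Guerra's interpolation.} As in \cite{T-LD} and \cite{AL}, we work with a fractional moment of $Z_N$. Given $0<m<1$, let $\mu$ be a measure on $[0,1]$ of mass $1-m$ and let $\zeta(s)=m+\mu([0,s])$. For $0\le t\le1$ write
$$
\eps=1-t,\qquad a=\beta^2\eps,\qquad L=\eps N,
$$
and let $\Psi$ be the solution on $[0,1]\times\mathbb R^N$ of
$$
\partial_s\Psi+\frac a2\bigl(\Delta\Psi+\zeta(s)|\nabla\Psi|^2\bigr)=0,\qquad
\Psi(1,x)=\log\sum_\sigma e^{\sqrt tH_N(\sigma)+x\cdot\sigma}.
$$
The interpolation is
$$
\varphi(t,\mu)=\frac1{Nm}\log\e e^{m\Psi(0,0)}-\frac a2\int_0^1s\zeta(s)ds .
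$$
Thus $\varphi(0,\mu)=\Par(\zeta)$ and $\varphi(1,\mu)=F_N(m):=(Nm)^{-1}\log\e Z_N^m$.

{\it Definition of a branch.} Draw $g$ under the change of density proportional to $e^{m\Psi(0,0)}$. Then solve
$$
dX_s=a\zeta(s)\nabla\Psi(s,X_s)ds+\sqrt a\,dW_s,\qquad X_0=0,
$$
with an independent Brownian motion $W$. Finally, draw $\sigma$ with probability proportional to $e^{\sqrt tH_N(\sigma)+X_1\cdot\sigma}$. This is the continuous form of the change of density in Lemma 3 of \cite{PT}, and expectations of functions of a branch will refer to it. Let $\F_s$ be generated by $g$ and $(X_r)_{r\le s}$. Let $R_s=\sigma^1\cdot\sigma^2/N$ be the overlap of two copies of $\sigma$ that are independent given $\F_s$, and let
$$
M_s=\e(\sigma|\F_s)=\nabla\Psi(s,X_s),\qquad Q_s=|M_s|^2/N,\qquad p(s)=\e Q_s=\e R_s .
$$
Guerra's formula reads
\begin{equation}
\partial_t\varphi(t,\mu)=-\frac{\beta^2}4\int\e(R_s-s)^2d\mu(s)=-\frac{\beta^2}{4}(B+V),
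\label{guerra}
\end{equation}
where
$$
B=\int(p(s)-s)^2d\mu(s),\qquad V=\int\Var(R_s)\,d\mu(s).
$$
It follows as in Theorems 2 to 4 of \cite{PT}, using a cascade whose first level has parameter $m$ and carries independent copies of $g$. Pairs that separate at that level contribute nothing.

{\it The choice of $\mu$.} From now on $m=N^{-1/6}$ and $N$ is large. Fix a smooth nonincreasing function $h$ equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Let $\omega=1/\log N$ and $s_j=2^{-j}$ for $j\ge0$, and define
$$
z_j(\mu)=m+\int h(s/s_j)d\mu(s),\qquad \lambda_j=\Bigl(1-\frac{z_j(\mu)}{\omega s_j}\Bigr)_+,\qquad
\Pi(\mu)=\frac\omega2\sum_{j\geq 0}\lambda_j^2s_j^3 .
$$
Only finitely many $\lambda_j$ can be nonzero. The penalty $\Pi$ discourages measures with little mass near zero. With $\zeta^\circ=\max(\zeta_*,m)$, let
\begin{equation}
D(t)=\Par(\zeta^\circ)-\min_\mu\Bigl(\varphi(t,\mu)+\frac a2\Pi(\mu)\Bigr).
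\label{D}
\end{equation}
Given $K\ge1$, call $\mu$ {\it $K$-regular} at time $t$ if $\zeta(s/2)\ge s/K$ for all $s\in[0,1]$ and, for every $s$ in the support of $\mu$,
\begin{equation}
p'(s)\le C_0\quad\mbox{ and }\quad p(s)-p(r)\le C_0(s-r)\ \mbox{ for }\ 0\le r\le s .
\label{reg}
\end{equation}
Here $C_0\geq 1$ is an absolute constant, fixed in the proof of the next result.

\begin{theorem}\label{Th2}
For $t<1$ we have $D(t)\ge0$, and every minimizer in (\ref{D}) is $K$-regular with
$$
K=C\Bigl(\log N+\frac1m\Bigl(\frac{D(t)}\eps\Bigr)^{1/3}\Bigr)
\quad\mbox{ and satisfies }\quad B+\Pi\le \frac{C\omega D(t)}\eps .
$$
\end{theorem}
It remains to bound $V$, which we do in two ways.

\begin{theorem}\label{Th3}
If $\eps\ge1/N$ and $\mu$ is $K$-regular, then
$$
V\le C\log^4N\Bigl(\frac1{Lm}+\Bigl(\frac KL\Bigr)^{2/3}\Bigr).
$$
\end{theorem}
This is a variant of the estimate behind the exponent $2/3$ in \cite{AL}. Several ideas that we use come from that paper: minimizing the finite-$N$ functional at each $t$, applying the Brascamp-Lieb inequality conditionally on $\sigma$ together with gauge symmetry, and averaging over quantile intervals. The main new estimate is the following.

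\begin{theorem}\label{Th4}
If $\eps\ge1/N$ and $\mu$ is $K$-regular, then
$$
V\le CB+C\log^4N\Bigl(\frac1{Lm}+\frac K{\eps L}\Bigr).
$$
\end{theorem}
Up to the factors $K$ and $\log N$, this improves on Theorem \ref{Th3} when $\eps\geq N^{-1/4}$, and the crossover gives the exponent $3/4$. The proof uses Talagrand's cavity method \cite{T-book}, which gives a linear equation for the fluctuations of the overlap at all levels of the cascade. We do not need to invert it. Its diagonal part is explicit, and the rest involves only averages over levels, which the Brascamp-Lieb inequality controls. Where the diagonal part degenerates, $\mu$ turns out to be concentrated near one point, and a direct bound applies.

\section{Properties of the minimizers.}

We first collect some standard facts. For $N=1$ they can be found in \cite{AC1}, \cite{AC2}, \cite{JT}, and the proofs do not depend on the dimension. For fixed $N$, the derivatives of $\Psi$ in $(g,x)$ are bounded and depend continuously on $s$ and on $\zeta\in L^1$. We have
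$$
\Psi(s,x)=\sup_v\e\Bigl[\Psi\Bigl(1,x+\sqrt a(W_1-W_s)+a\int_s^1\zeta v\,dr\Bigr)-\frac a2\int_s^1\zeta|v|^2dr\Bigr],
$$
where $g$ is fixed and $v$ ranges over bounded adapted processes. Hence $\Psi$ is jointly convex in $(g,x)$ and $\varphi$ is convex in $\mu$. The same representation for the Gaussian vector $g$ shows that $F_N(m)$ is convex in $m\ge0$, with $F_N(0)=F_N$; see \cite{Chen}. The derivative of $\varphi(t,\cdot)$ at $\mu$ in the direction $\mu'-\mu$ is
\begin{equation}
\frac a2\int_0^1(\zeta'(s)-\zeta(s))(p(s)-s)ds,
\label{var}
\end{equation}
where $\zeta'$ corresponds to $\mu'$. If $A_s=\nabla^2\Psi(s,X_s)$, It\^o's formula gives
\begin{equation}
dM_s=\sqrt aA_sdW_s,\qquad dA_s=-a\zeta(s)A_s^2ds+d(\mbox{martingale}).
\label{ito}
\end{equation}
In particular $p'(s)=a\e\|A_s\|^2/N$, where $\|\cdot\|$ is the Hilbert-Schmidt norm. Also $p(1)<1$, and $M_0=0$ because $\Psi$ is even in $x$.

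The solution of (\ref{pde1}) is even and convex in $x$, $|\Phi_x|\le1$, and each higher derivative in $x$ is bounded uniformly in $\zeta$. Let $dY_s=\beta^2\zeta\Phi_x(s,Y_s)ds+\beta dW_s$ with $Y_0=0$, and let $\Gamma(s)=\e\Phi_x(s,Y_s)^2$. Then
\begin{equation}
\Gamma(0)=0,\qquad\Gamma'=\beta^2\e\Phi_{xx}^2\le\beta^2,\qquad \Gamma''=\beta^4\e\bigl(\Phi_{xxx}^2-2\zeta\Phi_{xx}^3\bigr)\ \mbox{ a.e.}
\label{Gamma}
\end{equation}
For $\zeta=\zeta_*$ we have $\Gamma(s)=s$ and $\Gamma'(s)\le1$ on the support of $d\zeta_*$.

The fifth power in the next lemma goes back to Kondor \cite{Kondor}. For $\beta>1$ the lemma is contained in \cite{AL}, where it is deduced from \cite{Lopatto}; see also \cite{Pei}. We give a direct proof.

\begin{lemma}\label{L1}
There is $\rho=\rho(\beta)>0$ such that $\zeta_*(s)\ge\rho s$ on $[0,1]$. Moreover, $\Par(\max(\zeta_*,m))\le P+Cm^5$ for every $0<m<1$.
\end{lemma}
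\textbf{Proof.}
Take $\zeta=\zeta_*$. The function $w=-\Phi_{xxx}$ vanishes at $x=0$. Differentiating (\ref{pde1}) three times, we get for $x>0$
$$
w(s,x)=\e\Bigl[w(1,Y_1)\,e^{3\beta^2\int_s^1\zeta\Phi_{xx}}\,I(Y>0\mbox{ on }[s,1])\,\Big|\,Y_s=x\Bigr],
$$
where $w(1,x)=2\tanh x/\cosh^2x$. While $Y>0$, its drift lies in $[0,\beta^2]$. For $x\le1$ and $s\le1/2$, the process $x+\beta(W_r-W_s)$ stays positive and ends in $[1,2]$ with probability at least $x/C$. Therefore $w(s,x)\ge x/C$ in this range, and $\e\Phi_{xxx}(s,Y_s)^2\ge s/C$ for small $s$. If $s>0$ is in the support of $d\zeta_*$, then (\ref{Gamma}) gives
$$
0\ge s\Gamma'(s)-\Gamma(s)=\int_0^sr\Gamma''(r)dr\ge s^3/C-Cs^2\zeta_*(s-).
$$
Thus $\zeta_*(s-)\ge\rho s$, and we may take $\rho\le 1$. Applying this to the points of the support to the right of a given $s$, if there are any, proves the first claim.

For the second, we can assume that $\zeta_*(0)<m$. Then $\bar s=\inf\{s:\zeta_*(s)\ge m\}$ is in the support and $0<\bar s\le m/\rho$. Consider $\zeta=\zeta_*$ and $\zeta=\zeta^\circ$. On $[0,\bar s)$ both satisfy $\zeta\le m$ and $\e\Phi_{xxx}^2\le C\e Y_s^2\le Cm$, so $|\Gamma''|\le Cm$. For $\zeta_*$ we have $\Gamma(\bar s)=\bar s$, and hence $|\Gamma'(0)-1|\le Cm^2$. The two solutions coincide at time $\bar s$, and by (\ref{ito}) in dimension one both satisfy
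$$
\Phi_{xx}(0,0)=\e\Phi_{xx}(\bar s,\beta W_{\bar s})+O(m^2).
$$
So the function $\Gamma^\circ$ corresponding to $\zeta^\circ$ also has slope $1+O(m^2)$ at zero, and $|\Gamma^\circ(s)-s|\le Cm^3$ on $[0,\bar s]$. By convexity of $\Par$,
$$
\Par(\zeta^\circ)-P\le\frac{\beta^2}2\int_0^{\bar s}(\zeta^\circ-\zeta_*)(\Gamma^\circ(s)-s)ds\le Cm^5 .
$$
\qed

\textbf{Proof of Theorem \ref{Th2}.}
A minimizer $\mu$ exists by compactness. By (\ref{var}), it is supported on the points of minimum of
$$
U(s)=\int_s^1(p(r)-r)dr-\sum_j\lambda_js_j^2h(s/s_j).
$$
We have $U'=f-p$, where $f(s)=s-\sum_j\lambda_js_jh'(s/s_j)$. For each $s$ at most one term of this sum is nonzero, so $|f'|$ is bounded by an absolute constant $C'$. Since $U'(0)=0$ and $U'(1)>0$, every $s$ in the support satisfies $p(s)=f(s)\le C's$ and $p'(s)\le f'(s)\le C'$. For $\tau\le s/2$, the inequality $U(s-2\tau)\ge U(s)$ gives
$$
\tau\bigl(p(s)-p(s-\tau)\bigr)\le\int_{s-2\tau}^s(p(s)-p(r))dr\le\int_{s-2\tau}^s(f(s)-f(r))dr\le2C'\tau^2 .
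$$
For $\tau>s/2$ we use $p(s)\le C's$. This proves (\ref{reg}) with $C_0=2C'$.

Let $\mu^\circ$ correspond to $\zeta^\circ$. By Lemma \ref{L1}, $z_j(\mu^\circ)\ge\zeta^\circ(s_j/2)\ge\rho s_j/2$, while $z_j(\mu)\le\omega s_j$ whenever $\lambda_j>0$. Using (\ref{guerra}), the convexity of $\varphi$ and $\int U\,d(\mu^\circ-\mu)\ge0$, we get
$$
\Par(\zeta^\circ)-\varphi(t,\mu)\ge\varphi(t,\mu^\circ)-\varphi(t,\mu)\ge\frac a2\Bigl(\frac\rho2-\omega\Bigr)\sum_j\lambda_js_j^3 .
$$
Since $\Pi\le\omega\sum_j\lambda_js_j^3$ and $\omega$ is small, it follows that
\begin{equation}
\sum_j\lambda_js_j^3\le CD(t)/\eps .
\label{mult}
\end{equation}
This gives $D(t)\ge0$ and the bound on $\Pi$. The bound on $B$ follows as well, because $(h')^2\le Ch$ and therefore
$$
B=\sum_j\lambda_j^2s_j^2\int h'(s/s_j)^2d\mu(s)\le C\sum_j\lambda_j^2s_j^2z_j(\mu)\le C\omega\sum_j\lambda_js_j^3 .
$$
Finally, given $s>0$, choose $j$ with $s/4<s_j\le s/2$. If $\lambda_j\le1/2$, then $\zeta(s/2)\ge z_j(\mu)\ge\omega s/8$. Otherwise (\ref{mult}) gives $s\le C(D(t)/\eps)^{1/3}$, and we use $\zeta\ge m$.
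\qed

\section{Properties of the overlap along a branch.}

In this section and in the proof of Theorem \ref{Th4}, $\mu$ is $K$-regular and $\eps\ge1/N$. We parametrize $\mu$ by its quantiles $q_u=\inf\{s:\zeta(s)\ge u\}$, $m<u<1$, and call $u$ a {\it level}. The letters $u,u',z$ will denote levels, and we write $p_u,M_u,\F_u,\ldots$ for the values at time $q_u$. Let
$$
y_u=Q_u-p_u,\qquad \vartheta_u^2=\e(R_u-Q_u)^2,\qquad V_u=\Var(R_u)=\e y_u^2+\vartheta_u^2,
$$
so that $V=\int_m^1V_udu$ and $B=\int_m^1(p_u-q_u)^2du$. Our bounds will be stated in terms of
$$
\gamma_u=\frac{\log^2N}{L\max(m,q_u/K)}\ge\frac1N .
$$
The decay estimate in the next proof is familiar from stochastic localization \cite{Eldan}.

\begin{lemma}\label{L2}
We have $N^{-2}\e M_u^TA_uM_u+u\vartheta_u^2\le C\gamma_u$.
\end{lemma}
\textbf{Proof.}
Let $v$ be an $\F_r$-measurable unit vector and $f(s)=\e(v^TA_sv|\F_r)$ for $s\geq r$. By (\ref{ito}), $f'\le-a\zeta f^2$, and hence
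\begin{equation}
\e(A_s|\F_r)\le\Bigl(a\int_r^s\zeta\Bigr)^{-1}\mathrm{Id}.
\label{ric}
\end{equation}
Take $s=q_u$. If $s=0$ then $M_s=0$. Otherwise let $r_j=s(1-2^{-j})$ and $n=\lceil\log_2N\rceil$, and write
$$
M_s=\sum_{j=1}^n(M_{r_j}-M_{r_{j-1}})+(M_s-M_{r_n}).
$$
By (\ref{reg}), the $j$th increment $\Delta_j$ satisfies $\e|\Delta_j|^2\le CNs2^{-j}$. It is $\F_{r_j}$-measurable, so (\ref{ric}) gives $\e\Delta_j^TA_s\Delta_j\le CN/(a\zeta(s/2))$. The last term has second moment at most $C$, and we use $0\le A_s\le N\,\mathrm{Id}$ for it. The triangle inequality and $\zeta(s/2)\ge\max(m,s/K)$ give $\e M_s^TA_sM_s\le CN^2\gamma_u$.

Next, let $S_s=\Cov(\sigma|\F_s)$. Since $S_1=A_1$, (\ref{ito}) implies
$$
S_s=\e\Bigl(A_1+a\int_s^1A_r^2dr\Big|\F_s\Bigr),\qquad A_s=\e\Bigl(A_1+a\int_s^1\zeta(r)A_r^2dr\Big|\F_s\Bigr).
$$
Therefore $uS_u\le A_u\le S_u$. By (\ref{reg}), $\e\|A_u\|^2\le CN^2/L$, so
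\begin{equation}
\vartheta_u^2=N^{-2}\e\bigl(\|S_u\|^2+2M_u^TS_uM_u\bigr)\le\frac C{Lu^2}+\frac{C\gamma_u}u .
\label{theta}
\end{equation}
It remains to note that $u\ge\max(m,q_u/K)$, because $u>\zeta(q_u/2)$ if $q_u>0$.
\qed

The following lemma applies the argument of \cite{AL} to a different observable.

\begin{lemma}\label{L3}
For any bounded measurable $\eta$ and any $1$-Lipschitz $\psi$,
$$
\Var\Bigl(\int_m^1\eta(u)\psi(y_u)du\Bigr)\le C\int_m^1\eta(u)^2\gamma_udu .
$$
\end{lemma}
\textbf{Proof.}
Call the integral $F$. By Lemma \ref{L2}, it is enough to show for every $\mu$ that
$$
\Var F\le4N^{-2}\int\eta(u)^2\,\e M_u^TA_uM_u\,du.
$$
By approximation we can assume that $\psi$ is smooth and $\mu$ has finite support. By Girsanov's theorem, the density of $X$ given $g$, relative to the law of $\sqrt aW$, is $\exp\int_0^1\zeta(s)\,d\Psi(s,X_s)$. Integrating by parts, we see that given $\sigma$ the pair $(g,X)$ has a density proportional to
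$$
\exp\Bigl(\sqrt tH_N(\sigma)+\sigma\cdot X_1-\int_m^1\Psi(q_u,X_{q_u})du\Bigr)
$$
relative to a Gaussian measure. Only finitely many Gaussian coordinates are involved. Let ${\cal H}_u\ge0$ be the Hessian of $\Psi(q_u,X_{q_u})$ in these coordinates. The Lebesgue density has the form $e^{-G}$ with $\nabla^2G>\int{\cal H}_udu$. Moreover $\nabla F=\int\eta(u){\cal H}_uw_udu$, where $w_u$ is the direction that fixes $g$ and moves $X_{q_u}$ by $2\psi'(y_u)M_u/N$. The Brascamp-Lieb inequality \cite{BL} states that $\Var(F|\sigma)\le\e(\nabla F^T(\nabla^2G)^{-1}\nabla F|\sigma)$, and the Cauchy-Schwarz inequality gives
$$
\nabla F^T(\nabla^2G)^{-1}\nabla F\le\int\eta(u)^2w_u^T{\cal H}_uw_udu\le\frac4{N^2}\int\eta(u)^2M_u^TA_uM_udu .
$$
Finally, for $\tau\in\{-1,+1\}^N$ the map $(g_{ij},X_i,\sigma_i)\to(\tau_i\tau_jg_{ij},\tau_iX_i,\tau_i\sigma_i)$ preserves both $F$ and the law of the branch. So $F$ is independent of $\sigma$ and $\Var F=\e\Var(F|\sigma)$.
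\qed

\begin{lemma}\label{L4}
Let $J\subseteq(m,1)$ be an interval of positive length. There is a function $\delta_u\geq 0$ on $J$, bounded by the oscillation of $p_u$ on $J$, such that
$$
\int_J\delta_u^2du\le\frac8{|J|}\int_J\int_J(p_u-p_{u'})^2dudu',\qquad
\int_J\e(|y_u|-\delta_u)_+^2du\le C\log N\sup_J\gamma_u .
$$
\end{lemma}
\textbf{Proof.}
Let $u_0<u_1$ be the endpoints of $J$ and $\gamma=\sup_J\gamma_u$. Denote by $p_u^-,Q_u^-$ the averages of $p_z,Q_z$ over $(u_0,u)$, and by $p_u^+,Q_u^+$ the averages over $(u,u_1)$. Take $\delta_u=p_u^+-p_u^-$. The first bound is Hardy's inequality, applied to $p$ minus its mean on $J$.

Since $Q$ is a submartingale, $Q_u\le\e(Q_u^+|\F_u)$, and Lemma \ref{L3} gives
$$
\e(Q_u-p_u^+)_+^2\le\Var Q_u^+\le\frac{C\gamma}{u_1-u}.
$$
For $u_0<z<u$ we have $Q_u\ge Q_z+2M_z\cdot(M_u-M_z)/N$. The last term has second moment at most $4N^{-2}\e M_z^TS_zM_z\le C\gamma/(z-u_0)$, by Lemma \ref{L2}. Averaging over $z$ and using Minkowski's inequality and Lemma \ref{L3}, we get
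$$
\e(p_u^--Q_u)_+^2\le\frac{C\gamma}{u-u_0}.
$$
Both left hand sides are also at most $1$. Since $p_u^-\le p_u\le p_u^+$ and $\gamma\ge1/N$, integration in $u$ proves the second bound.
\qed

\textbf{Proof of Theorem \ref{Th3}.}
Given $\theta\ge N^{-2}$, split the levels into the intervals
\begin{equation}
J_j=\{u:\ j\theta\le p_u+q_u<(j+1)\theta\},\qquad 0\le j\le2/\theta .
\label{blocks}
\end{equation}
Both $p_u$ and $q_u$ vary by at most $\theta$ on $J_j$, so the function from Lemma \ref{L4} satisfies $\delta_u\le\theta$. By (\ref{reg}), $p_u\le C_0q_u$, and hence $\gamma_u\le CK\log^2N/(Lj\theta)$ on $J_j$ for $j\ge1$. On $J_0$ we use $\gamma_u\le\log^2N/(Lm)$. Summing over $j$ and using Lemma \ref{L2} for $\vartheta_u$, we obtain
\begin{equation}
\int_m^1\bigl(\e(|y_u|-\delta_u)_+^2+\vartheta_u^2\bigr)du\le C\Lambda(\theta),\qquad
\Lambda(\theta):=\log^4N\Bigl(\frac1{Lm}+\frac K{L\theta}\Bigr).
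\label{tail}
\end{equation}
Thus $V\le2\theta^2+C\Lambda(\theta)$, and we take $\theta=(K/L)^{1/3}$.
\qed

\section{Properties of the cavity field.}

We now need several branches at once. Consider a finite rooted tree whose root is at level $0$ and whose leaves are at level $1$, and let $u_{cd}$ be the level at which the paths to the leaves $c$ and $d$ separate. If $u_{cd}\le m$, these leaves carry independent branches. Otherwise their branches share $g$ and the field up to time $q_{u_{cd}}$, and continue independently. Let $R_{cd}$ be the overlap of their configurations and $e_c$ the last spin at the leaf $c$. Define
$$
y_{cd}=R_{cd}-p_{u_{cd}},\qquad y_{cd}^-=y_{cd}-e_ce_d/N
$$
if $u_{cd}>m$, and $y_{cd}=y_{cd}^-=0$ otherwise.

Given a tree, $\sum_c$ will denote integration over the position of a leaf $c$ with the following signed weights:
\begin{enumerate}
\item[(i)] $c$ is one of the existing leaves, with weight $1$;
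\item[(ii)] $c$ branches off an edge at level $z$, with weight $-dz$;
\item[(iii)] $c$ is a new child of a vertex at level $z$ with $k$ children, with weight $-(k-1)z$.
\end{enumerate}
The total weight is zero, and the total variation is twice the number of leaves. In $\sum_{c\ne d}$ we first add $c$ and then add $d$ to the resulting tree.

The coefficient of the last spin in $\sqrt tH_N$ is a Gaussian field with covariance $t\beta^2(R_{cd}-e_ce_d/N)$. Multiply it by $\sqrt\lambda$ and add $\sqrt{1-\lambda}$ times an independent field on the cascade with covariance $t\beta^2p_{u_{cd}}$ for $u_{cd}>m$, and zero otherwise. Denote by $\e^\lambda$ the expectation on a tree in this model, so that $\e^1=\e$.

\begin{lemma}\label{L5}
For any function $f$ of the configurations at the leaves of a tree,
$$
\frac d{d\lambda}\e^\lambda f=\frac{t\beta^2}2\sum_{c\ne d}\e^\lambda\bigl(f\,e_ce_d\,y_{cd}^-\bigr).
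$$
\end{lemma}
\textbf{Proof.}
First take a cascade with finitely many parameters $0=m_0<m_1=m<m_2<\cdots$, and let $q_u$ and $p_u$ be the corresponding step functions. By Lemma 3 of \cite{PT}, the tree formed by $n$ replicas from the Gibbs measure has the same law as for the unperturbed cascade. Given this tree, the expectation is $\e^\lambda$. By the Ghirlanda-Guerra identities for the cascade (\cite{BS}, or Chapter 2 of \cite{Pan}), the next replica becomes a new child of a given vertex of depth $r-1$ with $k\geq 1$ children with probability
$$
\frac1n\bigl((k-1)m_r+(m_r-m_{r-1})\bigr).
$$
Apply Gaussian integration by parts to $f$ times the indicator of a given tree. It produces pairs of old replicas with coefficient $1$, pairs involving one new replica with coefficient $-n$, and pairs of two new replicas with coefficient $n(n+1)$. These give the discrete form of the weights (i)--(iii). The terms with $c=d$ cancel, since the variance is constant and the total weight is zero. For $c\ne d$, the derivative of the covariance is $t\beta^2e_ce_dy_{cd}^-$. The general case follows by refining the levels, since for fixed $N$ all expectations are continuous under approximation of $q_u$ and $p_u$ by step functions.
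\qed

At $\lambda=0$ the last spins are independent of the other spins on any given tree. They follow the one-dimensional model (\ref{pde1}) in which level $u$ corresponds to the time
$$
\tilde q_u=tp_u+\eps q_u\le Cq_u .
$$
From now on $\Phi,Y,\Gamma$ refer to this model. We write
$$
\bar e_u=\Phi_x(\tilde q_u,Y_{\tilde q_u}),\qquad \Gamma_u=\Gamma(\tilde q_u)=\e^0\bar e_u^2\le Cq_u,\qquad\chi_u=\Gamma'(\tilde q_u),
$$
so that $\bar e_u$ is the conditional mean of the last spin at level $u$.

Fix $u>m$ and consider the tree with four leaves $1,2,3,4$ that separate at a single vertex $v$ of level $u$. Let $\kappa_{cd}=\e^0(e_1e_2-\Gamma_u)e_ce_d$.

\begin{lemma}\label{L6}
If $\psi$ is $1$-Lipschitz and $|\psi|\le\theta\le1$, then
$$
\e\,\psi(y_{34})(y_{12}+p_u-\Gamma_u)=\frac{t\beta^2}2\sum_{c\ne d}\kappa_{cd}\,\e\,\psi(y_{34})y_{cd}+O\Bigl(\theta(V_u+V)+\frac1N\Bigr).
$$
In particular,
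\begin{equation}
|p_u-\Gamma_u|\le C(V_u+V+1/N).
\label{mean}
\end{equation}
\end{lemma}
\textbf{Proof.}
If $f\ge0$ depends on two leaves, Lemma \ref{L5} gives $|\frac d{d\lambda}\e^\lambda f|\le C\e^\lambda f$, so $\e^\lambda f\le C\e f$. When at most four leaves are added to our tree, any two leaves separate either at $v$ or at a new vertex. The level of a new vertex has a bounded density under the absolute values of the weights. Therefore the integral of $\e^\lambda|y_{cd}^-y_{c'd'}^-|$ over the positions of $c\ne d$ and $c'\ne d'$ is at most $C(V_u+V+N^{-2})$.

Let $f=\psi(y_{34}^-)(e_1e_2-\Gamma_u)$. Then $\e^0f=0$, and Taylor's formula with two applications of Lemma \ref{L5} gives
$$
\e f=\frac{t\beta^2}2\sum_{c\ne d}\kappa_{cd}\,\e^0\psi(y_{34}^-)y_{cd}^-+O\bigl(\theta(V_u+V+N^{-2})\bigr).
$$
By Lemma \ref{L5} again, we can replace $\e^0$ by $\e$ in this sum with an error of the same size. Replacing $y^-$ by $y$ costs $O(1/N)$. By symmetry between the sites, we can then replace $e_1e_2$ by $R_{12}$ on the left. For (\ref{mean}), take $\psi=1$ and use $\e y_{cd}=0$.
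\qed

We split the sum in Lemma \ref{L6} into two parts. Let $\Sigma_u^0$ be the sum over the pairs that separate at $v$, and $\Sigma_u^1$ the sum over the other pairs. Let $\Xi_u=\e\,\psi(y_{34})y_u$, where $y_u=Q_u-p_u$ is evaluated at $v$. Note that $\Xi_u=\e\,\psi(y_{34})y_{12}$.

\begin{lemma}\label{L7}
We have $\frac12\beta^2\Sigma_u^0=\chi_u\Xi_u+O(q_u\vartheta_u^2)$.
\end{lemma}
\textbf{Proof.}
The leaves $c$ and $d$ descend from different children of $v$. If neither descends from the children that lead to $3$ and $4$, then $\e\,\psi(y_{34})y_{cd}=\Xi_u$ by conditional independence. Otherwise,
$$
|\e\,\psi(y_{34})y_{cd}-\Xi_u|=\bigl|\e(\psi(y_{34})-\psi(y_u))(y_{cd}-y_u)\bigr|\le\vartheta_u^2 .
$$
In that case two of the spins $e_1,e_2,e_c,e_d$ are independent of each other and of the other two, given the field at $v$. Hence $|\kappa_{cd}|\le2\Gamma_u\le Cq_u$.

It remains to compute the sum of $\kappa_{cd}$. The positions that descend from a given old child have total weight $1-(1-u)=u$. A new child has weight $-3u$, and a second new child has weight $-4u$. Summing over the positions $c$ that descend from the child leading to $1$, and conditioning on the field at $v$, we get
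$$
b:=\sum_c\e^0(e_1e_c|v)=1-\int_u^1\e^0(\bar e_z^2|v)dz=\Phi_{xx}(\tilde q_u,Y_{\tilde q_u})+u\bar e_u^2 .
$$
The last equality follows from (\ref{ito}) in dimension one, by integration by parts. Now classify the ordered pairs $(c,d)$ according to whether two, one or none of them descend from the children leading to $1$ and $2$. The total weights of these classes are
$$
2u^2,\qquad 4u(2u-3u)=-4u^2,\qquad 2u^2-12u^2+12u^2=2u^2 .
$$
They add up to zero, so the terms $\Gamma_u\e^0e_ce_d=\Gamma_u^2$ cancel, and
$$
\frac12\sum\kappa_{cd}=\e^0\bigl(b^2-2ub\bar e_u^2+u^2\bar e_u^4\bigr)=\e^0\Phi_{xx}^2=\chi_u/\beta^2 .
$$
\qed

The other pairs involve an integration over the level at which they separate. After an integration over $u$ as well, Lemma \ref{L3} can be applied to both factors.

\begin{lemma}\label{L8}
For any measurable $w$ with $|w|\le1$,
$$
\Bigl|\int_m^1w(u)\Sigma_u^1du\Bigr|\le\frac{CK\log^4N}L .
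$$
\end{lemma}
\textbf{Proof.}
Let $v'\ne v$ be the vertex at which $c$ and $d$ separate, and let $u'$ be its level. We can assume that $u'>m$. Adding $c$ and $d$ creates at most one vertex besides $v'$, and we denote its level by $z$. Say that a leaf {\it hangs} from a vertex if it is joined to it by a single edge. Up to exchanging $c$ and $d$, the leaf $d$ hangs from $v'$ and one of the following holds.
\begin{enumerate}
\item[(a)] $v'$ lies between the root and $v$. The leaf $c$ is old, or hangs from $v'$ or $v$, or leaves the old tree at a level $z>u'$.
\item[(b)] $v'$ lies on the edge from $v$ to an old leaf $i$. The leaf $c$ equals $i$, or hangs from $v'$, or leaves this edge at a level $z>u'$.
\item[(c)] $v'$ lies on a new path that leaves the old tree at $v$ or at a level $z$. The leaf $c$ hangs from $v'$.
\end{enumerate}
Specifying also the old edges involved, we get finitely many cases. In each of them the weight is a constant times $du'$, $u\,du'$, $u'du'$ or $du'dz$. For fixed $z$, the pair $(u,u')$ ranges over a rectangle or over the part of a square on one side of its diagonal. Fix a case and fix $z$. We absorb the factors $w(u)$, $u$ and $u'$, which are bounded by $1$, into the functions $\alpha,\alpha'$ below.

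In every case the tree contains a subtree ${\cal S}$ whose shape does not depend on $(u,u')$, such that all the remaining edges are leaves hanging from $v$ or $v'$. If there is no $z$, then ${\cal S}$ is a single path through $v$ and $v'$. It ends at $c$ if $c$ is old or hangs from $v$, and also in case (c); otherwise it ends at an old leaf. If $z$ is present, ${\cal S}$ consists of the paths to $c$ and to an old leaf, which separate at level $z$. The vertices $v$ and $v'$ are the points at levels $u$ and $u'$ on fixed paths of ${\cal S}$. The leaf $d$ and at least one of the leaves $1,2$ are outside ${\cal S}$.

Condition on the disorder, the fields and the spins on ${\cal S}$, and let
$$
\begin{array}{ll}
F_u=\e(\psi(y_{34})|{\cal S})-\e\,\psi(y_{34}),\qquad & F'_{u'}=\e(y_{cd}|{\cal S}),\\[3pt]
\alpha_u=\e^0(e_1e_2|{\cal S})-\Gamma_u, & \alpha'_{u'}=\e^0(e_ce_d|{\cal S}).
\end{array}
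$$
The leaves outside ${\cal S}$ are conditionally independent and $\e y_{cd}=0$, so
\begin{equation}
\kappa_{cd}\,\e\,\psi(y_{34})y_{cd}=\e^0(\alpha_u\alpha'_{u'})\;\e(F_uF'_{u'}).
\label{prod}
\end{equation}
The leaf outside ${\cal S}$ contributes a factor $\bar e_u$ or $\bar e_{u'}$. Hence $\e^0\alpha_u^2\le\Gamma_u$ and $\e^0(\alpha'_{u'})^2\le\Gamma_{u'}$. Next, $F_u$ is within $L^2$-distance $\vartheta_u$ of $\psi(y_u)-\e\,\psi(y_u)$, and $F'_{u'}$ is within $\vartheta_{u'}$ of $y_{u'}$. By Lemma \ref{L2}, for any bounded deterministic $\eta$,
$$
\Bigl(\int|\eta|\vartheta_udu\Bigr)^2\le\int_m^1\frac{du}u\int\eta^2u\vartheta_u^2du\le C\log N\int\eta^2\gamma_udu .
$$
Together with Lemma \ref{L3}, this gives
\begin{equation}
\e\Bigl(\int\eta(u)F_udu\Bigr)^2\le C\log N\int\eta(u)^2\gamma_udu,
\label{smooth}
\end{equation}
and the same holds for $F'$. Take $(\alpha,\alpha')$ independent of $(F,F')$, and use (\ref{smooth}) with $\eta=\alpha$ and $\eta=\alpha'$. By the Cauchy-Schwarz inequality, the integral of (\ref{prod}) over a rectangle $I\times I'$ is at most $(\nu(I)\nu(I'))^{1/2}$ in absolute value, where
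$$
\nu(I)=C\log N\int_Iq_u\gamma_udu\le\frac{CK\log^3N}L\,|I| .
$$
Up to a set of area $1/N$, on which (\ref{prod}) is bounded, a triangle is a union of $O(\log N)$ generations of dyadic squares. In each generation the side lengths add up to at most $1$. So the integral over a triangle is at most $CK\log^4N/L$. Integrating over $z$ and summing over the cases completes the proof.
\qed

\textbf{Proof of Theorem \ref{Th4}.}
Let $\theta=\eps/C_1$, with a large constant $C_1$ chosen below, and let $\psi(y)=\max(-\theta,\min(y,\theta))$. Lemmas \ref{L6} and \ref{L7} and (\ref{mean}) give
\begin{equation}
(1-t\chi_u)\,\Xi_u=\frac{t\beta^2}2\Sigma_u^1+O\Bigl(q_u\vartheta_u^2+\theta(V_u+V)+\frac1N\Bigr).
\label{cav}
\end{equation}
Call an interval $J_j$ in (\ref{blocks}) {\it stable} if $\chi_u\le1+\eps/2$ throughout it, and let ${\cal J}$ be the union of the stable intervals. On ${\cal J}$ we have $1-t\chi_u\ge\eps/2$. Multiply (\ref{cav}) by
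$$
w(u)=\frac{\eps\,I(u\in{\cal J})}{2(1-t\chi_u)}\in[0,1]
$$
and integrate. By Lemma \ref{L2}, $\int q_u\vartheta_u^2du\le CK\log^3N/L$, so Lemma \ref{L8} yields
$$
\int_{\cal J}\Xi_udu\le\frac{CK\log^4N}{\eps L}+\frac{C\theta}\eps V .
$$
For all real $y$ we have $y^2\le2y\psi(y)+4(|y|-\theta)_+^2$. Applying this to $y_{34}$ gives
$$
V_u\le2\Xi_u+8\e(|y_u|-\theta)_+^2+10\vartheta_u^2 .
$$
Since $\delta_u\le\theta$, (\ref{tail}) implies that
\begin{equation}
\int_{\cal J}V_udu\le C\Lambda(\theta)+\frac{C\theta}\eps V .
\label{stable}
\end{equation}

Now let $J=J_j$ be an interval that is not stable. By (\ref{Gamma}), $\Gamma'$ is $C$-Lipschitz, and $\tilde q_u$ varies by at most $\theta$ on $J$. So, if $C_1$ is large, $\Gamma'\ge1+\eps/4$ between any two values of $\tilde q_u$ on $J$. On the other hand,
$$
\Gamma(\tilde q_u)-\tilde q_u=\eps(p_u-q_u)+(\Gamma_u-p_u).
$$
By (\ref{reg}), $|p_u-p_{u'}|\le C_0|\tilde q_u-\tilde q_{u'}|$. Using (\ref{mean}), we get for $u,u'\in J$
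$$
|p_u-p_{u'}|\le C\bigl(|p_u-q_u|+|p_{u'}-q_{u'}|\bigr)+\frac C\eps\Bigl(V_u+V_{u'}+V+\frac1N\Bigr).
$$
The left hand side is also at most $\theta$, and therefore
$$
(p_u-p_{u'})^2\le C\bigl((p_u-q_u)^2+(p_{u'}-q_{u'})^2\bigr)+\frac{C\theta}\eps\Bigl(V_u+V_{u'}+V+\frac1N\Bigr).
$$
By the first bound in Lemma \ref{L4}, summing over these intervals gives
$$
\int_{{\cal J}^c}\delta_u^2du\le CB+\frac{C\theta}\eps\Bigl(V+\frac1N\Bigr).
$$
We have $V_u\le2\delta_u^2+2\e(|y_u|-\delta_u)_+^2+\vartheta_u^2$. Combining this with (\ref{tail}) and (\ref{stable}), we obtain
$$
V\le CB+C\Lambda(\theta)+\frac{C\theta}\eps V .
$$
The constants here do not depend on $C_1$, so we can choose $C_1$ to absorb the last term.
\qed

We can now deduce the main result.

\textbf{Proof of Theorem \ref{Th1}.}
The lower bound is Guerra's inequality \cite{Guerra}. For the upper bound we can assume that $N$ is large. The functions minimized in (\ref{D}) are uniformly Lipschitz in $t$, so $D$ is $C$-Lipschitz. At a point of differentiability, its derivative can be computed at any minimizer, and (\ref{guerra}) gives
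$$
D'(t)=\frac{\beta^2}4(B+V)+\frac{\beta^2}2\Pi .
$$
Let $E(t)=N^{3/4}D(t)$ and $\ell=\eps N^{1/4}$. Since $m=N^{-1/6}$, Theorem \ref{Th2} gives $K=C(\log N+(E/\ell)^{1/3})$. For $\eps\ge1/N$, Theorems \ref{Th2}, \ref{Th3} and \ref{Th4} imply that
$$
\eps E'(t)\le\frac{CE}{\log N}+C\log^4N\Bigl(1+\min\bigl(K^{2/3}\ell^{1/3},K/\ell\bigr)\Bigr).
$$
Use the first term in the minimum when $\ell\le1$ and the second when $\ell\ge1$. In both cases the minimum is at most $C(\log N+E^{1/3})$. By Young's inequality,
$$
(1-t)E'(t)\le\frac{CE(t)}{\log N}+C\log^{13/2}N .
$$
By Lemma \ref{L1}, $D(0)\le\Par(\zeta^\circ)-P\le Cm^5$, so $E(0)\le C$. Since $\int_0^{1-1/N}dt/(1-t)=\log N$, Gronwall's inequality gives $E(1-1/N)\le C\log^{15/2}N$. The remaining interval adds at most $C/N$ to $D$. Therefore
$$
P-F_N(m)\le\Par(\zeta^\circ)-F_N(m)=D(1)\le CN^{-3/4}\log^8N .
$$
It remains to pass from $F_N(m)$ to $F_N$. By (\ref{guerra}) with $2m$ in place of $m$, and by Lemma \ref{L1},
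$$
F_N(2m)\le\Par(\max(\zeta_*,2m))\le P+Cm^5 .
$$
By convexity in $m$,
$$
F_N\ge2F_N(m)-F_N(2m)\ge P-CN^{-3/4}\log^8N-CN^{-5/6},
$$
which proves the theorem.
\qed

\begin{thebibliography}{99}

\bibitem{AL} Aronow, P.M., Lopatto, P. (2026) Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model. arXiv:2609.09103.

\bibitem{ABMM} Aspelmeier, T., Billoire, A., Marinari, E., Moore, M.A. (2008) Finite-size corrections in the Sherrington-Kirkpatrick model. {\it J. Phys. A} {\bf 41}, 324008.

\bibitem{AC1} Auffinger, A., Chen, W.-K. (2015) On properties of Parisi measures. {\it Probab. Theory Related Fields} {\bf 161}, 817--850.

\bibitem{AC2} Auffinger, A., Chen, W.-K. (2015) The Parisi formula has a unique minimizer. {\it Comm. Math. Phys.} {\bf 335}, 1429--1444.

\bibitem{Billoire} Billoire, A. (2006) Numerical estimate of the finite-size corrections to the free energy of the Sherrington-Kirkpatrick model using Guerra-Toninelli interpolation. {\it Phys. Rev. B} {\bf 73}, 132201.

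\bibitem{BS} Bolthausen, E., Sznitman, A.-S. (1998) On Ruelle's probability cascades and an abstract cavity method. {\it Comm. Math. Phys.} {\bf 197}, 247--276.

\bibitem{BL} Brascamp, H.J., Lieb, E.H. (1976) On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. {\it J. Funct. Anal.} {\bf 22}, 366--389.

\bibitem{Chen} Chen, W.-K. (2023) A Gaussian convexity for logarithmic moment generating functions. Preprint.

\bibitem{Eldan} Eldan, R. (2020) Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. {\it Probab. Theory Related Fields} {\bf 176}, 737--755.

\bibitem{Guerra} Guerra, F. (2003) Broken replica symmetry bounds in the mean field spin glass model. {\it Comm. Math. Phys.} {\bf 233}, 1--12.

\bibitem{JT} Jagannath, A., Tobasco, I. (2017) Some properties of the phase diagram for mixed $p$-spin glasses. {\it Probab. Theory Related Fields} {\bf 167}, 615--672.

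\bibitem{Kondor} Kondor, I. (1983) Parisi's mean-field solution for spin glasses as an analytic continuation in the replica number. {\it J. Phys. A} {\bf 16}, L127--L131.

\bibitem{Lopatto} Lopatto, P. (2026) Full replica symmetry breaking in the Sherrington-Kirkpatrick model. arXiv:2607.11756.

\bibitem{Pan} Panchenko, D. (2013) {\it The Sherrington-Kirkpatrick Model.} Springer.

\bibitem{PT} Panchenko, D., Talagrand, M. (2007) Guerra's interpolation using Derrida-Ruelle cascades. Preprint, arXiv.

\bibitem{Parisi} Parisi, G. (1980) A sequence of approximated solutions to the S-K model for spin glasses. {\it J. Phys. A} {\bf 13}, L115--L121.

\bibitem{PST} Parisi, G., Sarra, L., Talamanca, L. (2018) Study of longitudinal fluctuations of the Sherrington-Kirkpatrick model. arXiv:1812.06334.

\bibitem{Pei} Pei, Y.R. (2026) Upper deviations of the Sherrington-Kirkpatrick free energy: the fifth-order law and the onset of constrained Parisi measures. arXiv:2610.06480.

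\bibitem{Ruelle} Ruelle, D. (1987) A mathematical reformulation of Derrida's REM and GREM. {\it Comm. Math. Phys.} {\bf 108}, 225--239.

\bibitem{SK} Sherrington, D., Kirkpatrick, S. (1975) Solvable model of a spin-glass. {\it Phys. Rev. Lett.} {\bf 35}, 1792--1796.

\bibitem{T-P} Talagrand, M. (2006) The Parisi formula. {\it Ann. of Math.} {\bf 163}, 221--263.

\bibitem{T-LD} Talagrand, M. (2007) Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis. {\it J. Stat. Phys.} {\bf 126}, 837--894.

\bibitem{T-book} Talagrand, M. (2011) {\it Mean Field Models for Spin Glasses. Volume I.} Springer.

\end{thebibliography}

\end{document}
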